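\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,fullpage}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{problem}{Problem}
\theoremstyle{definition}
\newtheorem{defn}{Definition}
\newtheorem{assumption}{Assumption}

\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\Sym}{\mathfrak S}
\newcommand{\Alt}{\mathfrak A}
\newcommand{\A}{\mathcal A}
\newcommand{\balpha}{\boldsymbol\alpha}
\DeclareMathOperator{\ord}{ord}

\title{Generic and Non-Hyperquadratic Series:\\ Frobenius Ancestors and Roth's Theorem in Characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $\alpha$ be a Laurent series over a field of characteristic $p$, algebraic of degree $d$ over the rational functions. Roth's theorem can fail for $\alpha$, and we ask how often and by how much. We prove that the irrationality exponent of $\alpha$ is exactly $2$ if $\alpha$ is a root of the generic polynomial of any bidegree, and at most $2+10/(d-5)$ if $d\ge 6$ and its Galois group contains the alternating group. It follows that, over a fixed finite field, almost all series of degree and height at most $N$ have exponent $2+O(1/N)$. We also show that a series which is not hyperquadratic has exponent at most $d/2$. This bound is optimal, and it gives Roth's theorem for every non-hyperquadratic quartic series.
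\end{abstract}

\section{Introduction}\label{sect:intro}

Let $k$ be a field of characteristic $p>0$, and give $k((T^{-1}))$ the absolute value $|\xi|=|T|^{\deg\xi}$, where $|T|>1$. For a series $\alpha\notin k(T)$, the irrationality exponent $\mu(\alpha)$ is the least upper bound of the $\mu$ for which
$$
\Bigl|\alpha-\frac ab\Bigr|<\frac1{|b|^{\mu}}
$$
can be solved in polynomials $a,b\in k[T]$ with $\deg b$ arbitrarily large.

One always has $\mu(\alpha)\ge2$. Suppose that $\alpha$ is algebraic of degree $d$ over $k(T)$. In characteristic zero we would have $\mu(\alpha)=2$, by Uchiyama's version of Roth's theorem \cite{Uch}. In characteristic $p$, Mahler \cite{Mah} proved that $\mu(\alpha)\le d$ and noticed that equality can occur. If $q$ is a power of $p$, then
\begin{equation}\label{eq:mahler}
\theta=\sum_{j\ge0}T^{-q^j}
\end{equation}
satisfies $\theta^q-\theta+T^{-1}=0$. For $Q$ a power of $q$, its truncation $\theta-\theta^Q$ has denominator $T^{Q/q}$ and lies at distance $|T|^{-Q}$ from $\theta$. Hence $\mu(\theta)=q$.

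Mahler's series is \emph{hyperquadratic}: some power $\alpha^{p^s}$, $s\ge1$, is the image of $\alpha$ under an element of $\mathrm{PGL}_2(k(T))$. Schmidt \cite{Sch} and Thakur \cite{Tha} showed that every rational number $\ge 2$ is the exponent of such a series. For all other algebraic series, Lasjaunias and de Mathan \cite{LdM}, following Osgood \cite{Osg} and Voloch \cite{Vol88}, proved the Thue bound
\begin{equation}\label{eq:LdM}
\mu(\alpha)\le\lfloor d/2\rfloor+1 .
\end{equation}
Voloch \cite{Vol95} gave examples of exponent $d/2$, so (\ref{eq:LdM}) is not far from the truth. Outside the hyperquadratic class, the exponent has been computed only for special series; see \cite{AAB,Fir,Las}. Two questions arise.

\begin{problem}\label{prob:general}
Does a general algebraic series in characteristic $p$ satisfy Roth's theorem?
\end{problem}

\begin{problem}\label{prob:thue}
What is the best bound for the exponent of a non-hyperquadratic series of degree $d$?
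\end{problem}

Kim, Thakur and Voloch \cite{KTV} obtained bounds from the deformation theory of curves attached to $\alpha$. Assuming a characteristic $p$ form of Vojta's conjecture, they showed that series giving general curves have exponents approaching $2$. Adamczewski \cite[Section 5.1.2]{Ada} records Problem~\ref{prob:general} for finite fields, and suggests counting the series of bounded degree and height. To our knowledge, every unconditional bound known so far for a general series grows with $d$.

We answer Problem~\ref{prob:general} affirmatively when ``general'' means that the coefficients of the equation are algebraically independent. When it refers to counting over a fixed finite field, we prove that the exponent tends to $2$ in probability. In that setting we obtain the exact value $2$ for almost all series only in degree $4$. The answer to Problem~\ref{prob:thue} is $d/2$: this bound always holds, and it is attained whenever $p\nmid d$.

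Our method resembles an idea of Bugeaud, Krieger and Shallit \cite{BKS}. They observed that a long block of zeros in an automatic word descends from a short block under iteration of the underlying morphism, up to bounded changes at the ends. Its endpoints grow in proportion to a power of the base, so its quality as an approximation can be read from the ancestor. By Christol's theorem \cite{Chr}, the digits of an algebraic series over a finite field are automatic, and the role of the morphism is played by Frobenius. (Firicel \cite{Fir} used this to bound $\mu(\alpha)$ in terms of an automaton.) Blocks of digits detect only very special denominators, however. We define ancestors that account for arbitrary approximations, and then show that an ancestor of high quality forces the conjugates of $\alpha$ into special position.

Section~\ref{sect:defn} contains the definitions and the statements. Ancestors are constructed in Section~\ref{sect:anc} and compared with the conjugates in Section~\ref{sect:conj}. Section~\ref{sect:generic} treats the generic polynomial, and Section~\ref{sect:count} the counting problem. Section~\ref{sect:examples} gives series of exponent $d/2$ and some further examples.

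\section{Exponents of approximation and conjugates}\label{sect:defn}

Throughout, $K=k(T)$, and $\alpha\in k((T^{-1}))$ is algebraic of degree $d\ge2$ over $K$. Its minimal polynomial in $k[T][X]$ is $f$, and its \emph{height} is $\deg_Tf$. It is standard that $f$ is separable and remains irreducible over $\overline k(T)$. Its roots in $\overline K$ are $\alpha_1,\dots,\alpha_d$. Most of our arguments also apply to Mahler's exponents $w_n$, for which we refer to \cite{Oot}.

\begin{defn}\label{def:wn}
Let $1\le n<d$. The exponent $w_n(\alpha)$ is the supremum of the $w$ such that, for arbitrarily large $h$, some nonzero $P\in k[T][X]$ satisfies
$$
\deg_XP\le n,\qquad \deg_TP\le h,\qquad |P(\alpha)|\le|T|^{-wh}.
$$
\end{defn}

Linear algebra gives $w_n(\alpha)\ge n$, and we have $\mu(\alpha)=1+w_1(\alpha)$.

\begin{defn}
Let $G$ be the Galois group of $f$ over $\overline k(T)$, and let $\iota(\alpha)$ be its index in the symmetric group $\Sym_d$. Let $\delta(\alpha)$ be the least total degree of a nonzero polynomial over $\overline{\F}_p$ that vanishes at the $d$-tuple of elementary symmetric functions of $\alpha_1,\dots,\alpha_d$. If there is none, $\delta(\alpha)=\infty$.
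\end{defn}

Our first result is Roth's theorem for the generic series.

\begin{thm}\label{thm:generic}
Let $d\ge2$ and $H\ge1$, and let
$$
f=\sum_{i=0}^H\sum_{j=0}^d a_{ij}T^iX^j,
$$
where the $a_{ij}\in k$ are algebraically independent over $\F_p$. Then $\mu(\alpha)=2$ for every root $\alpha\in k((T^{-1}))$ of $f$.
\end{thm}

The next theorem applies to every algebraic series, over any $k$.

\begin{thm}\label{thm:galois}
For $1\le n<d$,
$$
\frac1{1+w_n(\alpha)}\ \ge\ \frac1d\Bigl\lfloor\frac d{n+1}\Bigr\rfloor-\frac{n\,\iota(\alpha)}{\max\{d,\delta(\alpha)\}} .
$$
\end{thm}

Taking $n=1$, we see that a large Galois group is enough to come close to Roth's bound.

\begin{cor}\label{cor:galois}
If $G=\Sym_d$ and $d\ge4$, then $\mu(\alpha)\le2+4/(d-2)$ for even $d$, and $\mu(\alpha)\le2+6/(d-3)$ for odd $d$. If $G$ contains the alternating group $\Alt_d$ and $d\ge6$, then $\mu(\alpha)\le2+10/(d-5)$.
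\end{cor}

A second kind of bound comes from the way the conjugates cluster at a single valuation.

\begin{thm}\label{thm:cluster}
Let $1\le n<d$ and $m\ge1$. Fix a valuation of $\overline K$ and an element $\gamma\in\mathrm{PGL}_2(\overline K)$. Suppose that $n+1$ distinct elements of the residue field each occur as the residue of at least $m$ of $\gamma\alpha_1,\dots,\gamma\alpha_d$. Then $w_n(\alpha)\le d/m-1$.
\end{thm}

This leads to the solution of Problem~\ref{prob:thue}.

\begin{thm}\label{thm:thue}
If $\alpha$ is not hyperquadratic, then $d\ge4$ and $\mu(\alpha)\le d/2$. In particular, every non-hyperquadratic quartic series has $\mu(\alpha)=2$.
\end{thm}

\begin{thm}\label{thm:sharp}
For every $d\ge4$ prime to $p$, there is a non-hyperquadratic $\alpha\in\F_p((T^{-1}))$ of degree $d$ with $\mu(\alpha)=d/2$.
\end{thm}

Now fix a finite field $\F_q$. Let $\A(d,H)$ be the set of series in $\F_q((T^{-1}))$ of degree $d$ and height at most $H$. Let $\A(N)$ be the set of those whose degree and height are both at most $N$.

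\begin{thm}\label{thm:count}
The following hold as $N$ or $H$ tends to infinity, with constants depending on $q$ and, in the last two parts, on $d$.
\begin{enumerate}
\item There is $c_1>0$ such that all but a proportion $O(\exp(-c_1N/\log^2N))$ of the $\alpha\in\A(N)$ satisfy $2\le\mu(\alpha)\le2+10/(N-5)$.
\item Let $d\ge4$. All but a proportion $O(Hq^{-H/2})$ of the $\alpha\in\A(d,H)$ satisfy
$$
\mu(\alpha)\le\frac d{\lfloor d/2\rfloor}+O(H^{-1/d}).
$$
\item Let $d\ge4$ be even. The proportion of $\alpha\in\A(d,H)$ with $\mu(\alpha)=2$ is bounded away from $0$. For $d=4$ it is $1-O(q^{-H})$.
\end{enumerate}
\end{thm}

Theorems~\ref{thm:galois}, \ref{thm:cluster} and~\ref{thm:thue} are proved in Section~\ref{sect:conj}. Theorems~\ref{thm:generic}, \ref{thm:count} and~\ref{thm:sharp} are proved in Sections~\ref{sect:generic}, \ref{sect:count} and~\ref{sect:examples}, respectively.

Theorem~\ref{thm:generic} needs transcendental constants, and Theorem~\ref{thm:count} falls short of the strongest form of Problem~\ref{prob:general} over finite fields:

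\medskip
\noindent\textbf{Unproven Assertion}. \emph{The proportion of $\alpha\in\A(N)$ with $\mu(\alpha)=2$ tends to $1$.}
\medskip

To prove it by our method, one would have to show that infinitely many determinants are nonzero at $(\alpha_1,\dots,\alpha_d)$. In general we can only bound the order to which they vanish.

\section{Ancestors of good approximations}\label{sect:anc}

The aim of this section is Proposition~\ref{prop:ancestor}. The plan (compare \cite[Section 3]{BKS}) is this:
\begin{enumerate}
\item An ancestor is a polynomial whose coefficients involve two copies of the splitting field of $f$. Its descendants are obtained by applying a power $Q$ of Frobenius to the second copy.
\item The orders of zeros and poles of the descendants are controlled by fixed multiples of $Q$, up to bounded errors.
\item Given a good approximation, we choose $Q$ at its scale. Only finitely many ancestors then have to be considered.
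\item Comparing the approximation with their descendants shows that one of these ancestors is essentially as good as the approximation.
\end{enumerate}
The last step is the determinant argument of Thue's method. The use of Frobenius powers in place of Thue's first good approximation is in the spirit of \cite{Vol88,LdM}.

By Hensel's lemma, the coefficients of $\alpha$ lie in a finitely generated field. The conditions of Definition~\ref{def:wn} are linear in $P$, so $w_n(\alpha)$ is the same over every field containing these coefficients. The same is true of $G$ and $\delta(\alpha)$. After shrinking $k$ and then making a finite extension, we may therefore assume the following.

\begin{assumption}\label{as}
The field $k$ is finitely generated. The splitting field $L$ of $f$ over $K$ has Galois group $G$ and constant field $k$. The places of $L$ above $T=\infty$ have degree one, and $o$ is a further place of degree one.
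\end{assumption}

Let $g$ be the genus of $L$. Let $S$ be the set of places above $\infty$, and $e$ their common ramification index. For $v\in S$, the completion $L_v$ contains $k((T^{-1}))$, so $\alpha=\alpha_i$ in $L_v$ for exactly one $i$. This partitions $S$ into sets $S_1,\dots,S_d$. They are permuted transitively by $G$, so they have the same size. For $P\in k[T][X]$ and $v\in S_i$,
\begin{equation}\label{eq:ord}
\ord_vP(\alpha_i)=-e\deg P(\alpha).
\end{equation}

Let $R\subset L$ be the ring of functions with no pole outside $o$, and let $R_j$ be the subspace of functions with a pole of order at most $j$. By the Riemann--Roch theorem, $\dim_kR_j\ge j+1-g$. We fix $n$ with $1\le n<d$. Given an integer $c\ge1$, put
$$
M=c|S|,\qquad I_i=\{\varphi\in R:\ \ord_v\varphi\ge c\text{ for all }v\in S_i\}.
$$
Each $I_i$ is an ideal of codimension at most $M/d$ in $R$.

\begin{defn}
For a field $\Lambda\supset k$ and a point $x=(x_1,\dots,x_d)\in\Lambda^d$, let $V_j(x)$ be the $\Lambda$-vector space of polynomials $B\in(\Lambda\otimes_kR_j)[X]$ of degree at most $n$ such that
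$$
B(x_i)\in\Lambda\otimes_kI_i\qquad(1\le i\le d).
$$
\end{defn}

Thus $V_j(x)$ is the kernel of a matrix $A_j(x)$ with $(n+1)\dim R_j$ columns. Its rows form $d$ groups of at most $M/d$ rows each. The entries in the $i$th group are polynomials in $x_i$ of degree at most $n$, with coefficients in $k$.

Let $\F$ be the algebraic closure of $\F_p$ in $L$. It is a finite subfield of $k$, and $L\otimes_\F L$ is a domain. Let $\Omega$ be the fraction field of $L\otimes_\F k$. We regard it as an extension of $k$ \emph{through the second factor}, and put
$$
\balpha=(\alpha_1\otimes1,\dots,\alpha_d\otimes1)\in\Omega^d .
$$
If $k$ is finite, then simply $\F=k$ and $\Omega=L$.

\begin{defn}
An \emph{ancestor} of order $c$ and weight $j$ is a nonzero $B\in(L\otimes_\F R_j)[X]$ of degree at most $n$ such that $B(\alpha_i\otimes 1)\in L\otimes_\F I_i$ for all $i$. For $Q$ a power of $|\F|$, let
$$
\pi_Q:L\otimes_\F L\to L,\qquad u\otimes\varphi\mapsto u\varphi^Q .
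$$
The \emph{descendants} of $B$ are the polynomials $\pi_Q(B)\in L[X]$.
\end{defn}

Since $L\otimes_\F R=(L\otimes_\F k)\otimes_kR$, ancestors are the nonzero elements of $V_j(\balpha)$ with denominators cleared. For Mahler's series (\ref{eq:mahler}) over $\F_q$, take $o$ to be the pole of $\theta$. Then $X-\theta\otimes1+1\otimes\theta$ is an ancestor of order $1$ and weight $1$. The roots of its descendants are the truncations $\theta-\theta^Q$, and $M/j=q$ is the exponent of $\theta$.

\begin{lem}\label{lem:orders}
Let $B$ be an ancestor of order $c$ and weight $j$. There is an effective divisor $\sum_v E_v\,v$, independent of $Q$, such that:
\begin{enumerate}
\item the coefficients of $\pi_Q(B)$ have order at least $-E_v$ at each $v\ne o$, and at least $-jQ-E_o$ at $o$;
\item $\ord_v\pi_Q(B)(\alpha_i)\ge cQ-E_v$ for $v\in S_i$.
\end{enumerate}
\end{lem}
\begin{proof}
Write the coefficients of $B$ as finite sums of tensors $u\otimes\varphi$ with $\varphi\in R_j$. Write each $B(\alpha_i\otimes1)$ as such a sum with $\varphi\in I_i$. Take a divisor that bounds the poles of the finitely many $u$ involved.
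\end{proof}

The next lemma is classical; compare \cite{GV}.

\begin{lem}\label{lem:nonzero}
If $\Phi\in L\otimes_\F L$ is nonzero, then $\pi_Q(\Phi)\ne0$ for all large $Q$.
\end{lem}
\begin{proof}
Write $\Phi=\sum_{l=1}^ru_l\otimes\varphi_l$, where the $u_l$ are linearly independent over $\F$ and $\varphi_l\neq 0$. Let $W_Q$ be the $L$-span of the vectors $(y_1,\dots,y_r)$ of $Q$th powers that satisfy $\sum y_lu_l=0$. The spaces $W_Q$ decrease, so they are eventually equal to some $W$. The entries of the reduced echelon basis of $W$ are $Q$th powers for every $Q$. As $L$ is finitely generated, they lie in $\F$. The independence of the $u_l$ now gives $W=0$.
\end{proof}

\begin{lem}\label{lem:basis}
For every $c$ there are ancestors $B_0,\dots,B_n$ of order $c$ and weights $j_0,\dots,j_n$, whose coefficient matrix has nonzero determinant, and such that
$$
j_0+\dots+j_n\le M+(n+1)g .
$$
\end{lem}
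\begin{proof}
Expansion in a local parameter $z$ at $o$ embeds $\Omega\otimes_kR$ in $\Omega((z))$. Taking the coefficient of $z^{-j}$ maps $V_j(\balpha)$ onto a subspace $U_j\subset\Omega^{n+1}$, with kernel $V_{j-1}(\balpha)$. Put $r_j=\dim(U_0+\dots+U_j)$. Then
\begin{equation}\label{eq:dim}
(n+1)(j+1-g)-M\le\dim V_j(\balpha)\le r_0+\dots+r_j .
\end{equation}
Hence $r_j=n+1$ for large $j$. Choose successively $B_a\in V_{j_a}(\balpha)$ whose images in $U_{j_a}$ form a basis of $\Omega^{n+1}$, in such a way that $r_j=\#\{a:j_a\le j\}$ for all $j$. Their determinant is nonzero, since its coefficient of $z^{-j_0-\dots-j_n}$ is nonzero. For large $j$ the right side of (\ref{eq:dim}) equals $\sum_a(j+1-j_a)$, which gives the inequality. Finally, clear denominators.
\end{proof}

\begin{prop}\label{prop:ancestor}
Let $0<w<w_n(\alpha)$, and put $C=|S|+(n+1)g$. For arbitrarily large $c$ there is an ancestor of order $c$ and weight
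$$
j\le\frac M{1+w}+C .
$$
\end{prop}
\begin{proof}
Fix $c_0\ge1$, and take pairs $(P,h)$ as in Definition~\ref{def:wn} with $h\to\infty$. For each large $h$, choose a power $Q$ of $|\F|$ and an integer $c$ such that
\begin{equation}\label{eq:scale}
c_0\le c<|\F|\,c_0,\qquad cQ\le e(1+w)h<(c+1)Q .
\end{equation}
Passing to a subsequence, we may suppose that $c$ is constant. Then $Q\to\infty$. Take $B_0,\dots,B_n$ from Lemma~\ref{lem:basis}. Below, $O(1)$ denotes a quantity bounded independently of $P$ and $h$.

By Lemma~\ref{lem:nonzero}, for large $Q$ the $\pi_Q(B_a)$ form a basis of the polynomials of degree at most $n$ over $L$. One of them, say $\pi_Q(B_b)$, can be exchanged for $P$. Let $\Delta\in L\setminus\{0\}$ be the determinant of the resulting basis, whose rows are the coefficient vectors.

The coefficients of $P$ have no pole outside $S$. By Lemma~\ref{lem:orders},
$$
\sum_{v\notin S}\deg v\cdot\ord_v\Delta\ \ge\ -Q\sum_{a\ne b}j_a-O(1).
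$$
Now let $v\in S_i$. Replace the column of constant terms by the column of values at $\alpha_i$, which does not change $\Delta$. In the row of $P$, the old entries have order at least $-eh$. By (\ref{eq:ord}) and (\ref{eq:scale}), the new entry has order at least $ewh\ge cQ-eh$. In the other rows, the old entries have order at least $-O(1)$ and the new entry at least $cQ-O(1)$. Therefore
$$
\ord_v\Delta\ \ge\ cQ-eh-O(1)\ \ge\ cQ-\frac{(c+1)Q}{1+w}-O(1).
$$
The divisor of $\Delta$ has degree zero. Adding these estimates and dividing by $Q$, we find
$$
\sum_{a\ne b}j_a\ \ge\ M-\frac{M+|S|}{1+w}-O(1/Q).
$$
By Lemma~\ref{lem:basis}, $j_b\le(M+|S|)/(1+w)+(n+1)g+O(1/Q)$. For large $Q$ this is at most $M/(1+w)+C$.
\end{proof}

\section{Ancestors, clusters and Galois groups}\label{sect:conj}

We now bound the weight of an ancestor from below. Everything rests on a count of zeros.

\begin{lem}\label{lem:zeros}
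Let $k_1$ be $\F$ or $k$, let $\Lambda\supset k_1$ be a field, and let $B\in(\Lambda\otimes_{k_1}R_j)[X]$ be nonzero of degree at most $n$. Let $\zeta_0,\dots,\zeta_n\in\Lambda$ be distinct. Suppose that, for each $t$, we have $B(\zeta_t)\in\Lambda\otimes_{k_1}I_i$ for at least $m$ indices $i$. Then $j\ge mM/d$.
\end{lem}
\begin{proof}
Some $B(\zeta_t)$ is nonzero. So the intersection of $R_j$ with $m$ of the ideals $I_i$ contains a nonzero function. It has at most $j$ poles and at least $mM/d$ zeros.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:cluster}}]
Let $\mathcal O$ be the valuation ring and $\Lambda$ its residue field. Both contain $\F$. Let $B$ be an ancestor of order $c$ and weight $j$. Write $\gamma^{-1}X=(aX+b)/(a'X+b')$, and put
$$
B^*(X)=(a'X+b')^nB(\gamma^{-1}X)\in(\overline K\otimes_\F R_j)[X].
$$
Multiply $B^*$ by a scalar so that its coordinates in an $\F$-basis of $R_j$ lie in $\mathcal O$ and one of them is a unit. Whenever $\gamma\alpha_i\in\mathcal O$, we have $B^*(\gamma\alpha_i)\in\mathcal O\otimes_\F(R_j\cap I_i)$. The reduction of $B^*$ therefore satisfies the hypotheses of Lemma~\ref{lem:zeros}, and $j\ge mM/d$.

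By Proposition~\ref{prop:ancestor}, for $0<w<w_n(\alpha)$ we get $m/d\le1/(1+w)+C/M$ with $M$ arbitrarily large. The theorem follows.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:thue}}]
We use the known description of hyperquadratic series by cross-ratios (compare \cite{BL}), and recall the argument. Quadratic series are hyperquadratic, because $1,\alpha,\alpha^p$ are linearly dependent over $K$ and $\alpha^p\notin K$. Let $d\ge3$, and suppose that all cross-ratios of four conjugates lie in a finite field $\F_Q$. This condition is empty for $d=3$. The homography that sends $\alpha_i$ to $\alpha_i^Q$ for $i=1,2,3$ then does so for all $i$. It is consequently Galois invariant, hence defined over $K$, and $\alpha$ is hyperquadratic.

So if $\alpha$ is not hyperquadratic, some homography sends four conjugates to $0,\lambda,1,\infty$, with $\lambda$ transcendental over $\F_p$. Extend the $\lambda$-adic valuation of $\F_p(\lambda)$ to $\overline K$. The map $z\mapsto z/(z+\sqrt\lambda)$ sends these four points to
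$$
0,\qquad\frac{\sqrt\lambda}{1+\sqrt\lambda},\qquad\frac1{1+\sqrt\lambda},\qquad1,
$$
whose residues are $0,0,1,1$. Apply Theorem~\ref{thm:cluster} with $n=1$ and $m=2$.
\end{proof}

When the conjugates do not cluster, we use the fact that an ancestor of small weight makes a determinant vanish to high order. The following lemma is an inequality of Waldschmidt--Skoda type. Its proof is the Frobenius argument of Hochster and Huneke \cite{HH}.

\begin{lem}\label{lem:mult}
Let $\Psi\in\F[Y_1,\dots,Y_d]$ be nonzero of total degree at most $D$, and suppose that it vanishes to order at least $m\ge1$ at $y\in L^d$. Then $m\le D$, and some nonzero polynomial over $\F$ of total degree at most $dD/m$ vanishes at $y$.
\end{lem}
\begin{proof}
The first claim is clear. Let $\rho$ be a power of $p$, and put $l=\lfloor d\rho/m\rfloor+1$. As $\F$ is perfect, we can write
$$
\Psi^l=\sum_{b\in\{0,\dots,\rho-1\}^d}Y^b\,\Psi_b^{\rho},\qquad\Psi_b\in\F[Y].
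$$
Choose $b$ with $\Psi_b\ne0$ and $|b|=b_1+\dots+b_d$ maximal. The Hasse derivative of $\Psi^l$ of multi-order $b$ is $\Psi_b^\rho$. Since $|b|<d\rho<lm$, it vanishes at $y$. Finally, $\deg\Psi_b\le lD/\rho\le dD/m+D/\rho$. Degrees are integers, so a large $\rho$ gives the result.
\end{proof}

\begin{prop}\label{prop:main}
Let $\eta>0$. Suppose that, for every $c$, there are a field $\Lambda\supset k$ and a point $x\in\Lambda^d$ such that $V_j(x)=0$ for all $j<\eta M$. Then
$$
\frac1{1+w_n(\alpha)}\ \ge\ \eta-\frac{n\,\iota(\alpha)}{\max\{d,\delta(\alpha)\}} .
$$
\end{prop}
\begin{proof}
Let $0<w<w_n(\alpha)$, and let $B$ be an ancestor of order $c$ and weight $j$ given by Proposition~\ref{prop:ancestor}. Put $j'=\lceil\eta M\rceil-1$ and $s=j'-j+1-g$, so that
$$
s\ \ge\ M\Bigl(\eta-\frac1{1+w}\Bigr)-C-g .
$$
It suffices to prove that
\begin{equation}\label{eq:goal}
s\le\frac{n\,\iota(\alpha)\,M}{\max\{d,\delta(\alpha)\}},
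\end{equation}
since we may then let $c\to\infty$ and $w\to w_n(\alpha)$. We may assume $s\ge1$.

By hypothesis, $A_{j'}(x)$ has full column rank at some point. So $A_{j'}(X_1,\dots,X_d)$ has a nonzero minor $\Theta\in k[X_1,\dots,X_d]$ that uses all its columns. The degree of $\Theta$ in each variable is at most $nM/d$.

The space $V_{j'}(\balpha)$ contains $B\cdot(\Omega\otimes_kR_{j'-j})$, and so it has dimension at least $s$. After an invertible linear change of columns over $\Omega$, at least $s$ columns of the matrix vanish at $\balpha$. Hence $\Theta$ vanishes to order at least $s$ at $\balpha$.

Write $\Theta=\sum_l t_l\Theta_l$, with $t_l\in k$ linearly independent over $\F$ and $\Theta_l\in\F[X_1,\dots,X_d]$ nonzero. The value at $\balpha$ of a Hasse derivative $\partial\Theta$ is $\sum_l(\partial\Theta_l)(\alpha_1,\dots,\alpha_d)\otimes t_l$. Thus $\Theta_1$ vanishes to order at least $s$ at $(\alpha_1,\dots,\alpha_d)\in L^d$. Its coefficients are fixed by $G$, so it vanishes to the same order at $(\alpha_{\sigma(1)},\dots,\alpha_{\sigma(d)})$ for all $\sigma\in G$. It follows that
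$$
\prod_{\sigma\in\Sym_d}\Theta_1(X_{\sigma(1)},\dots,X_{\sigma(d)})
$$
vanishes to order at least $|G|s$ at $(\alpha_1,\dots,\alpha_d)$.

This product is symmetric, of degree at most $D=d!\,nM/d$ in each variable. It is therefore a polynomial $\Psi$ of \emph{total} degree at most $D$ in the elementary symmetric functions. The Jacobian of these functions is $\pm\prod_{i<i'}(X_i-X_{i'})$, which is nonzero at $(\alpha_1,\dots,\alpha_d)$. So $\Psi$ vanishes to order at least $|G|s$ at the corresponding point. Lemma~\ref{lem:mult} gives $|G|s\le D$ and $\delta(\alpha)\le dD/(|G|s)$. Together these are (\ref{eq:goal}).
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:galois}}]
Put $m=\lfloor d/(n+1)\rfloor$. Choose $x\in\overline k^{\,d}$ in which $n+1$ distinct values each occur at least $m$ times. By Lemma~\ref{lem:zeros}, Proposition~\ref{prop:main} applies with $\eta=m/d$.
\end{proof}

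\section{Ancestors and the generic polynomial}\label{sect:generic}

For even $d$, Theorem~\ref{thm:generic} already follows from Theorem~\ref{thm:galois}, since $\delta(\alpha)=\infty$. For odd $d$ the conjugates cannot be split into two equal groups, and we must use the fact that the curve attached to $L$ is also generic. We degenerate it to a nodal curve, as in the theory of limit linear series \cite{EH}. The argument works for either parity.

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:generic}}]
The polynomial $f$ is irreducible over $K$. Its $d+1$ coefficients in $k[T]$ are algebraically independent over $\overline\F_p$, so $\delta(\alpha)=\infty$. It is enough to verify the hypothesis of Proposition~\ref{prop:main} with $n=1$ and $\eta=1/2$.

The polynomial $f_\infty=\sum_ja_{Hj}X^j$ is separable and irreducible over $\F_p(a_{ij})$. By Hensel's lemma, the roots of $f$ in $\overline k[[T^{-1}]]$ are determined by their constant terms, which are the roots of $f_\infty$. Thus all pairs $(f,\alpha)$ as in the theorem correspond under isomorphisms of their fields of coefficients, and we are free to choose a convenient one.

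\medskip\noindent\emph{The degeneration.}
Take $b\in\overline\F_p[T]$ of degree $H$ with $b'\ne0$ and $b(0)\neq0$. Take distinct nonzero $\xi_2,\dots,\xi_d\in\overline\F_p$ such that each $b(T)-1/\xi_i$ has $H$ distinct nonzero roots. Let $f_1$ be a polynomial of the same bidegree as $f$, whose coefficients are algebraically independent over $\F_p$ and lie in an algebraically closed field $\kappa$. Over $\kappa[[\varepsilon]]$, put
$$
f=(b(T)X-1)\prod_{i=2}^d(X-\xi_i)+\varepsilon f_1 .
$$
Its coefficients are algebraically independent over $\F_p$. Let $\alpha$ be the root whose constant term is $0$ modulo $\varepsilon$.

Modulo $\varepsilon$, the curve $f=0$ in $\PP^1\times\PP^1$ is the union of $Z_1:X=1/b(T)$ and the lines $Z_i:X=\xi_i$. Its only singularities are the $H$ transversal intersections of $Z_1$ with each $Z_i$. They lie over distinct values of $T$, different from $0$ and $\infty$. Since $f_1$ is nonzero at these points, the scheme $f=0$ has an \'etale local equation $yy'=\varepsilon$ at each of them.

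Let $\mathcal C\subset\PP^1\times(\PP^1)^d$ be the $\kappa[[\varepsilon]]$-scheme of tuples $(T;X_1,\dots,X_d)$ such that $\prod_i(X-X_i)$ is proportional to $f(T,X)$ as a binary form. Near the special fiber, and \'etale locally on the $T$-line, $f$ is a product of pairwise coprime factors, all linear except for at most one quadratic factor. So $\mathcal C$ is locally a disjoint union of copies of the $T$-line or of the double cover defined by that factor. Hence $\mathcal C$ is a regular projective surface with smooth generic fiber, and its special fiber is reduced with only ordinary double points.

The special fiber has $d!$ components $Y$. They are copies of the $T$-line, indexed by the orderings of $Z_1,\dots,Z_d$. Two components meet exactly when their orderings differ by exchanging $Z_1$ with another $Z_i$, and then they meet in $H$ points. So every component carries $r=(d-1)H$ nodes, and $Y\cdot Y=-r$.

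These exchanges generate $\Sym_d$, so the special fiber is connected, and the generic fiber is geometrically connected. Thus $G=\Sym_d$, and the generic fiber is the curve of $L$, with $X_i=\alpha_i$. Its points above $T=0$ and $T=\infty$ are rational over $\kappa((\varepsilon))$. Assumption~\ref{as} therefore holds for a finitely generated $k\subset\kappa((\varepsilon))$, with $o$ above $T=0$.

The $d!$ points of $S$ extend to sections of $\mathcal C$, one through each component. The section through $Y$ belongs to $S_{i(Y)}$, where $i(Y)$ is the position of $Z_1$ in the ordering $Y$. Note that $i(Y)\ne i(Y')$ whenever distinct components $Y$ and $Y'$ meet.

\medskip\noindent\emph{The lower bound for $j$.}
Let $x_1,\dots,x_d\in\kappa$ be distinct, and let $B_0+B_1X$ be a nonzero element of $V_j(x)$ over $\Lambda=\kappa((\varepsilon))$. Extend the line bundle of the divisor $jo$ to $\mathcal C$. Twist it by components of the special fiber so that $B_0$ and $B_1$ become sections that do not both vanish on any component. Let $j_Y$ be the degree of this bundle on $Y$. Then $j_Y\ge0$ and $\sum_Yj_Y=j$.

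Put $s_Y=B_0+x_{i(Y)}B_1$. Let $u_Y\in\{0,1,\dots,\infty\}$ be the order of $s_Y$ along $Y$, and let $\bar u_Y=\min\{u_Y,c/r\}$. If $u_Y$ is finite, the divisor of $s_Y$ is $u_YY$ plus an effective divisor that does not contain $Y$ but contains $c$ times the section through $Y$. Intersecting with $Y$ gives $j_Y\ge c-ru_Y$. As $j_Y\ge0$, in all cases
\begin{equation}\label{eq:first}
j_Y\ge c-r\bar u_Y .
\end{equation}
We claim that also
\begin{equation}\label{eq:second}
j_Y\ge\sum_{Y'}\bar u_{Y'},
\end{equation}
where $Y'$ runs over the neighbors of $Y$, counted once for each of the $r$ nodes. If $u_Y=0$, this follows from (\ref{eq:first}), since the sum is at most $c$. If $u_Y>0$, then $B_1|_Y\ne0$, and for each neighbor
$$
s_{Y'}|_Y=(x_{i(Y')}-x_{i(Y)})\,B_1|_Y .
$$
Thus $B_1|_Y$ vanishes to order at least $u_{Y'}$ at each point of $Y\cap Y'$, which proves (\ref{eq:second}).

Add (\ref{eq:first}) and (\ref{eq:second}), and sum over $Y$. The terms $\bar u_Y$ cancel, and we are left with $2j\ge c\,d!=M$. So $V_j(x)=0$ for $j<M/2$, as required.
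\end{proof}

\section{Counting algebraic series over a finite field}\label{sect:count}

In this section $k=\F_q$. Let $\mathcal P(d,H)$ be the set of $f\in\F_q[T][X]$ with $\deg_Xf\le d$ and $\deg_Tf\le H$, with the uniform probability.

\begin{lem}\label{lem:irred}
The probability that $f\in\mathcal P(d,H)$ is a product of two factors of positive degree in $X$ is at most $d(H+1)q^{1-H}$. If $d\ge3$ and this quantity is small enough in terms of $q$, then $|\A(d,H)|\ge c_2|\mathcal P(d,H)|$, where $c_2>0$ depends only on $q$.
\end{lem}
\begin{proof}
The factors lie in $\mathcal P(d_1,H_1)$ and $\mathcal P(d_2,H_2)$, for some $d_1,d_2\ge1$ with $d_1+d_2=d$ and $H_1+H_2=H$. Each such choice has probability at most $q^{1-d_1H_2-d_2H_1}\le q^{1-H}$. This gives the first claim.

With probability $(q-1)/q^2$, the coefficient of $T^H$ in $f$ has a simple root at $X=0$. In that case $f$ has a root in $\F_q((T^{-1}))$. The probability that $f\neq0$ has a nonconstant factor in $\F_q[T]$ is at most
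$$
\sum_{r\ge1}q^rq^{-(d+1)r}\le\frac1{q^3-1}<\frac{q-1}{q^2}.
$$
The probability that $\deg_Xf<d$ is $q^{-H-1}$. So a proportion of the polynomials that is bounded away from zero are irreducible of degree $d$ in $X$ and have a root. Each series arises from at most $q-1$ of them.
\end{proof}

A nonzero polynomial in $\mathcal P(d,H)$ has at most $d$ roots. Hence a set of minimal polynomials of probability $\epsilon$ accounts for $O(d\epsilon\,|\A(d,H)|)$ series.

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:count}}]
1. We follow van der Waerden's method of reduction modulo primes. Take $f\in\mathcal P(N,N)$. The event $\deg_Xf<N$ has probability $q^{-N-1}$ and can be discarded. Let $r=\lceil\log_q2N\rceil$. There are at least $q^r/(2r)$ monic irreducible polynomials of degree $r$ in $\F_q[T]$, so we can choose $\lfloor N/r\rfloor$ of them. The reductions of $f$ modulo these primes are independent and uniformly distributed.

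Let $\ell$ be a prime number with $N/2<\ell\le N-3$. A given reduction is nonzero and has an irreducible factor of degree $\ell$ with probability at least $1/(4\ell)$. These events are disjoint for different $\ell$, and $\sum_\ell1/\ell\gg1/\log N$. So, apart from a set of probability $O(\exp(-c_3N/\log^2N))$ with $c_3>0$, some reduction has such a factor, necessarily simple.

Suppose that this holds and that $f$ is the minimal polynomial of a series $\alpha$ of degree $N$. By Hensel's lemma, $f$ has an irreducible factor of degree $\ell$ over a completion of $\F_q(T)$. So $\ell$ divides the order of its Galois group over $\F_q(T)$, and this group contains an $\ell$-cycle. The group is transitive and $\ell>N/2$, so it is primitive. By Jordan's theorem \cite[Theorem 13.9]{Wie}, a primitive group of degree $N$ containing a cycle of prime length at most $N-3$ contains $\Alt_N$. The subgroup $G$ is normal with cyclic quotient, so it contains $\Alt_N$ too. Now apply Corollary~\ref{cor:galois}.

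2. Suppose that $\delta(\alpha)\le\delta_0$. As $\F_q(T)$ and $\overline\F_q$ are linearly disjoint over $\F_q$, the $d+1$ coefficients of $f$ are a zero of a nonzero form of degree $\delta_0$ over $\F_q$. There are at most $q^{(\delta_0+1)^d}$ such forms. Each coefficient ranges over $q^{H+1}$ elements of $\F_q[T]$, so a given form vanishes with probability at most $\delta_0q^{-H-1}$. The total probability is at most
\begin{equation}\label{eq:SZ}
\delta_0\,q^{(\delta_0+1)^d-H-1}.
\end{equation}
Take $\delta_0=\lfloor(H/2)^{1/d}\rfloor-1$, and apply Theorem~\ref{thm:galois} with $\iota(\alpha)\le(d-1)!$.

3. Impose that $f(0,X)=X^{d/2}(X-1)^{d/2}$ and that the coefficient of $T^H$ is $X$. This has probability $q^{-2d-2}$. Under these conditions, a given prime of degree $r\le H$ divides $f$ with probability at most $q^{-(d+1)\min\{r,H-1\}}$. For large $H$ these probabilities add up to less than $1/2$. By Lemma~\ref{lem:irred}, a positive proportion of $\mathcal P(d,H)$ consists of irreducible polynomials of this shape. Each has a root $\alpha\in\F_q((T^{-1}))$. Theorem~\ref{thm:cluster}, applied at a valuation above $T=0$ with $m=d/2$, gives $\mu(\alpha)=2$.

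Finally, let $f=a_4X^4+\dots+a_0$, and let $\lambda$ be a cross-ratio of its roots. We have the classical identity
\begin{equation}\label{eq:j}
\frac{(\lambda^2-\lambda+1)^3}{\lambda^2(1-\lambda)^2}=\frac{(12a_0a_4-3a_1a_3+a_2^2)^3}{\operatorname{disc}f}.
\end{equation}
The right side is a nonconstant ratio of two forms of degree $6$ in the $a_i$. If $\alpha$ is hyperquadratic, then $\lambda^Q=\lambda$ for some power $Q>1$ of $p$. The value of (\ref{eq:j}) then lies in $\F_q$, and so $\delta(\alpha)\le6$. By (\ref{eq:SZ}), this has probability $O(q^{-H})$. Theorem~\ref{thm:thue} applies to all the other quartics.
\end{proof}

\section{The number $d/2$ as an irrationality exponent}\label{sect:examples}

As Voloch does in \cite{Vol95}, we apply a quadratic map to a series that attains Mahler's bound.

\begin{proof}[\textbf{Proof of Theorem~\ref{thm:sharp}}]
Let $\theta\in1+T^{-1}\F_p[[T^{-1}]]$ satisfy $\theta^d=1+T^{-1}$, as in \cite{Osg}. It has degree $d$ by Eisenstein's criterion. For a power $Q\equiv1\pmod d$ of $p$, put $r_Q=(T/(T+1))^{(Q-1)/d}$. Then $\theta=r_Q\theta^Q$, so
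$$
|\theta-r_Q|=|\theta-1|^Q=|T|^{-Q}.
$$
Let $\psi\in K(X)$ have degree $t\geq 1$ and be regular at $\theta$, with $\psi(\theta)\notin K$. Then $\psi(r_Q)$ has a denominator of degree at most $tQ/d+O(1)$, and it lies within $O(|T|^{-Q})$ of $\psi(\theta)$. Hence
\begin{equation}\label{eq:psi}
\mu(\psi(\theta))\ge d/t .
\end{equation}

Take $\alpha=\theta+T\theta^2$, and put $y=T\theta$. The conjugates of $\alpha$ are $\zeta\theta+T\zeta^2\theta^2$ with $\zeta^d=1$. Their differences $(\zeta-\zeta')\theta(1+(\zeta+\zeta')y)$ are nonzero, so $\alpha$ has degree $d$. A cross-ratio of four of them is a nonzero constant times
$$
\frac{(1+(\zeta_1+\zeta_2)y)(1+(\zeta_3+\zeta_4)y)}{(1+(\zeta_1+\zeta_3)y)(1+(\zeta_2+\zeta_4)y)}.
$$
This is not constant, because $\zeta_2\ne\zeta_3$ and $\zeta_1\ne\zeta_4$. So $\alpha$ is not hyperquadratic. By (\ref{eq:psi}) and Theorem~\ref{thm:thue}, $\mu(\alpha)=d/2$.
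\end{proof}

\noindent\textbf{\emph{Remark 1}}. The integer part in Theorem~\ref{thm:galois} cannot be removed. Let $d\ge3$ be odd and prime to $p$, and keep the series $\theta$ above. By linear algebra, every element of $K(\theta)$ is $\psi(\theta)$ for some $\psi$ of degree at most $(d-1)/2$. Take $\alpha=\sum_{i<d}u_i\theta^i$, where the $u_i\in k$ are algebraically independent over $\F_p$. Then $\delta(\alpha)=\infty$, and (\ref{eq:psi}) and Theorem~\ref{thm:galois} give $\mu(\alpha)=2d/(d-1)$. This is why Section~\ref{sect:generic} is needed in odd degree.

\medskip
\noindent\textbf{\emph{Remark 2}}. Mills and Robbins \cite{MR} considered the root in $\F_p((T^{-1}))$ of $X^4+X^2-TX+1$, and Lasjaunias \cite{Las} deduced from its continued fraction that $\mu=2$ when $p=3$. For this quartic, (\ref{eq:j}) equals
$$
\frac{13^3}{144+140T^2-27T^4}.
$$
By Theorem~\ref{thm:thue}, $\mu=2$ in every characteristic other than $13$.

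\medskip
\noindent\textbf{\emph{Remark 3}}. Let $u\in k[X]$ be monic with $n+1$ distinct nonzero roots and degree $n+1$, and let $m\ge1$. The equation $T\alpha=u(\alpha)^m$ has a solution in $T^{-1}k[[T^{-1}]]$, of degree $(n+1)m$. Theorem~\ref{thm:cluster}, applied above $T=0$, gives $w_n(\alpha)=n$. These are explicit series of arbitrarily large degree for which $w_n$ takes the value that Schmidt's theorem gives in characteristic zero.

\end{document}
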